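\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\St}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}

\title[Analyticity and slices for moduli stacks]{Analyticity and Slices for the Teichm\"uller and Riemann Moduli Stacks}
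\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Teichm\"uller and Riemann moduli stacks of every compact manifold are Artin analytic, with no bound on the automorphism groups, and that so is the stack of all compact complex spaces. We then prove a slice theorem for arbitrary Artin analytic stacks. Every reductive subgroup $H$ of a stabilizer gives a smooth chart $[Z/H]$ with $Z$ Stein, and this chart is \'etale when $H$ is open in the stabilizer. This answers a question of Rydh. Finally, ``\'etale'' cannot be improved to ``open embedding'': a rational surface disproves Meersseman's conjecture that the Teichm\"uller and Kuranishi stacks agree near K\"ahler points.
\end{abstract}

\maketitle

\section{Introduction.}

The moduli theory of compact Riemann surfaces of genus at least two rests on three facts. The Teichm\"uller space is a complex manifold. The Riemann moduli space is locally the quotient of a Kuranishi space by an automorphism group. And small Kuranishi spaces are open subsets of the Teichm\"uller space.

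In higher dimension, automorphism groups jump under deformation, and these statements have to be formulated for stacks. Meersseman \cite{M1} introduced the Teichm\"uller stack $\T(X)$ and the Riemann moduli stack $\M(X)$ of a compact oriented manifold $X$. He proved that they are Artin analytic if the dimension $h^0$ of the automorphism group is bounded on the set of complex structures \cite[Theorems 2.13 and 2.14]{M1}. This excludes $X=\mathbb S^2\times\mathbb S^2$, for which he obtains a direct limit of analytic stacks. The bound is still assumed in the later papers \cite{D3} and \cite{M3}. Under it, Doan \cite{D3} showed that the diagonals are representable.

The second fact suggests an analytic version of the slice theorem of Alper, Hall and Rydh \cite{AHR}. Rydh asked whether an analytic stack is \'etale locally a quotient stack near a point with reductive stabilizer \cite[Question 1.2]{D3}. Doan treats in \cite{D3} certain Deligne--Mumford stacks, certain quotient stacks, and the stacks $\T(X)$ and $\M(X)$. For the last two he uses local group actions on Kuranishi families of manifolds, constructed in \cite{D2}. Formal equivariant deformations go back to Rim \cite{Ri}; see also \cite{D4} for isolated singularities.

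The third fact leads to a question of Catanese \cite{Ca}, which \cite{M1} singles out in the case where no non-trivial automorphism is isotopic to the identity. Meersseman calls a point \emph{exceptional} if $\T(X)$ is not locally isomorphic there to the Kuranishi stack. In \cite{M3} he conjectures that no K\"ahler point is exceptional, and he leaves open whether any exceptional point exists.

In this paper we show that the first fact holds without any hypothesis, even for singular spaces. The second holds \'etale locally at every point with reductive stabilizer, in every Artin analytic stack. The third fails already for rational surfaces. Precise statements are in Section \ref{secdef}.

These results are not equally deep. Analyticity follows quickly from classical theorems by the method of Artin \cite{Ar}. For $\T(X)$ and $\M(X)$ it could also be obtained by taking a disjoint union of the atlases of \cite{M1} and using \cite{D3}. The main work lies in the slice theorem.

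\section{Definitions and statements of the main results.}\label{secdef}

\subsection{Stacks and groupoids.}
Complex spaces are Hausdorff and may be non-reduced. Their dimension need only be locally finite. Stacks are taken with respect to open coverings. A complex space is \emph{Artinian} if it has one point; a morphism from it is \emph{centred} at the image of that point. By Krull's intersection theorem, morphisms that agree on all Artinian subspaces are equal.

A morphism $P\to S$ is \emph{smooth} if it is locally a projection $S\times\C^d\to S$. By \cite{Gro}, smoothness at $p\in P$ is equivalent to the following \emph{lifting criterion}: if $A\subset A'$ are Artinian, $\gamma:A\to P$ is centred at $p$, and $v:A'\to S$ extends the projection of $\gamma$, then $\gamma$ extends to a lift of $v$.

In a groupoid $s,t:R\rightrightarrows U$ of complex spaces, $1_u$ is the unit at $u$, and the product $gg'$ is defined when $s(g)=t(g')$. Formulas written with points are meant as identities of morphisms. The groupoid is \emph{smooth} if $s$ and $t$ are.

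\begin{definition}[\cite{M1}]
A stack is \emph{Artin analytic} if it is the stackification of a smooth groupoid of complex spaces.
\end{definition}

Such a stack has a representable diagonal \cite[\S2]{D3}. A complex Lie group is \emph{reductive} if it is the complexification of a compact Lie group, possibly disconnected.

\begin{definition}\label{defetale}
Let a complex Lie group $H$ act holomorphically on $Z$. A morphism $[Z/H]\to\St$ to an Artin analytic stack is \emph{smooth} if $Z\to\St$ is smooth. It is \emph{\'etale} if moreover, for each point $y$ of $\St$, the action of $H$ on the manifold $Z\times_\St y$ has open orbits and discrete stabilizers.
\end{definition}

This is the usual notion for morphisms that need not be representable.

\subsection{The moduli stacks.}
A \emph{family} is a proper flat morphism of complex spaces. Let $\mathcal C$ be the stack of all families.

Let $X$ be a compact connected oriented smooth manifold. Let $\mathcal I$ be the space of complex structures compatible with its orientation, and let $V\subset\mathcal I$ be open. The stack $\M(X,V)$ consists of the smooth families each of whose fibres is isomorphic to $(X,J)$ for some $J\in V$.

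Such a family $\mathcal X\to S$ is locally trivial as a $C^\infty$ bundle. Hence the isotopy classes of orientation-preserving diffeomorphisms from $X$ to its fibres form a covering space of $S$. A \emph{marking} is a section of this covering, or equivalently a reduction of the structure group to the identity component $\Diff^0(X)$. The stack $\T(X,V)$ consists of the marked objects of $\M(X,V)$, with morphisms preserving the markings. For $V=\mathcal I$ we write $\M(X)$ and $\T(X)$.

The stabilizer of a point $X_0$ is $\Aut(X_0)$ in $\mathcal C$ and in $\M(X,V)$. In $\T(X,V)$ it is $\Aut^1(X_0):=\Aut(X_0)\cap\Diff^0(X)$. We denote the Kuranishi family of $X_0$ by $\mathcal K_0\to K_0$ and its base point by $0$.

\subsection{Statement of the main results.}

\begin{theorem}\label{main}
Let $\St$ be $\T(X,V)$ or $\M(X,V)$, for arbitrary $X$ and $V$, or let $\St=\mathcal C$.
\begin{enumerate}[\rm(i)]
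\item The stack $\St$ is Artin analytic, with representable and separated diagonal. A disjoint union of Kuranishi spaces is a smooth atlas.
\item Let $X_0$ be a point of $\St$ with stabilizer $G$, and let $H\subset G$ be a reductive subgroup. The germ of the Kuranishi family of $X_0$ has a representative $\mathcal Z\to Z$, with $Z$ Stein, on which the whole group $H$ acts holomorphically, extending its action on $X_0$. The induced morphism $[Z/H]\to\St$ is smooth. It is \'etale if $H$ is open in $G$.
\end{enumerate}
\end{theorem}

Part (ii) comes from a general theorem, which answers Rydh's question.

\begin{theorem}\label{slice}
Let $\St$ be an Artin analytic stack, $x$ a point with stabilizer $G$, and $H\subset G$ a reductive subgroup. There are a Stein space $Z$ with a holomorphic action of $H$, a fixed point $z\in Z$, and a smooth morphism
\[
f:[Z/H]\longrightarrow\St
\]
which sends $z$ to $x$ and induces the inclusion $H\subset G$. If $H$ is open in $G$, in particular if $H=G$, then $f$ can be chosen \'etale.
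\end{theorem}

Unlike in \cite{AHR}, nothing is assumed about the other stabilizers. Reductivity cannot be dropped (Remark \ref{reductive}). The next theorem shows that the conclusion cannot be strengthened to an open embedding, nor to a map with finite fibres. In both of its parts $G$ is discrete, so $K_0\to\T(X)$ is \'etale.

\begin{theorem}\label{sharp}
\begin{enumerate}[\rm(i)]
\item There is a projective surface $X_0$, a blow-up of $\PP^2$ in seven points, with $\Aut^1(X_0)=\{1\}$ and the following property. Every neighbourhood of $0$ in $K_0$ contains two distinct points that are isomorphic in $\T(X)$, and also a point with non-trivial group $\Aut^1$.
\item There is a compact complex threefold $X_0$, with no non-zero holomorphic vector field, such that $K_0$ contains an embedded disc through $0$ in which the points isomorphic to $X_0$ in $\T(X)$ are dense.
\end{enumerate}
\end{theorem}

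When $\Aut^1(X_0)$ is trivial, the Kuranishi stack is the space $K_0$. So the surface in (i) is an exceptional K\"ahler point, contrary to the conjecture of \cite{M3}. Part (ii) gives an example with infinite fibres, which was expected but not found in \cite{M2}.

\subsection{Strategy of proof and organization of the paper.}
Section \ref{secatlas} constructs the atlas. Section \ref{seclocal} is the core of the paper. Given a smooth groupoid and a compact subgroup $L$ of a stabilizer, we deform the elements of $L$ to arrows starting at nearby objects. We single out one such deformation by an integral equation that is invariant under translation by $L$. Uniqueness of the solution then forces the group law.

Averaging an approximate action is an old idea; see Grove, Karcher and Ruh \cite{GKR}, and Zung \cite{Zu} for proper Lie groupoids. Our equation is solved by one application of the implicit function theorem, so it works over singular and non-reduced spaces.

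In Section \ref{secslice} we pass from $L$ to its complexification by orbit convexity. This technique is due to Heinzner \cite{He} and was used for moduli of Fano manifolds by Inoue \cite{In}. Theorem \ref{main} is deduced in Section \ref{secstructure}, and Theorem \ref{sharp} is proved in Section \ref{secex}.

\section{The Kuranishi atlas.}\label{secatlas}

We use two classical theorems.

\begin{theorem}[Douady \cite{Do1}, Pourcin \cite{Po}]\label{isom}
Let $\mathcal X$ and $\mathcal Y$ be families over $S$. The functor sending $S'\to S$ to the set of $S'$-isomorphisms between their pull-backs is represented by a Hausdorff complex space $\Isom_S(\mathcal X,\mathcal Y)$.
\end{theorem}

This space is the open part of the relative Douady space of $\mathcal X\times_S\mathcal Y$ formed by the graphs of isomorphisms.

A family $\mathcal K\to U$ is \emph{formally versal} at $u\in U$ if the following holds. Let $A\subset A'$ be Artinian, let $\mathcal X$ be a family over $A'$, and let $\kappa:A\to U$ be centred at $u$. Then any isomorphism $\mathcal X|_A\simeq\kappa^*\mathcal K$ extends, together with $\kappa$, over $A'$.

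\begin{theorem}\label{versal}
Every compact complex space $X_0$ is the fibre over $0$ of a family $\mathcal K_0\to K_0$ which is formally versal at every point of $K_0$ and whose Kodaira--Spencer map at $0$ is bijective.
\end{theorem}

The semi-universal family is due to Kuranishi \cite{Ku} for manifolds, and to Douady \cite{Do2} and Grauert \cite{Gr} in general. That it remains versal at nearby points is the openness of versality of Bingener \cite{Bi} and Flenner \cite{Fl}.

Let $\St$ be as in Theorem \ref{main}, and let $X_0$ be a point of $\St$. After shrinking $K_0$, the Kuranishi family is an object of $\St$. For $\mathcal C$ this is clear. In the other cases, the family is smooth over a neighbourhood of $0$, and a $C^\infty$ trivialization gives a continuous map $K_0\to\mathcal I$. The preimage of $V$ is open, and a marking of $X_0$ extends to nearby fibres. Choose such a family for each isomorphism class of points of $\St$, and let $\mathcal K\to U$ be their disjoint union.

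\begin{proposition}\label{atlas}
The diagonal of $\St$ is representable and separated. The groupoid $R:=U\times_\St U\rightrightarrows U$ is smooth, and its stackification is $\St$.
\end{proposition}

\begin{proof}
For $\mathcal C$ and $\M(X,V)$, the first assertion is Theorem \ref{isom}. Suppose $\mathcal X$ and $\mathcal Y$ are marked. Their pull-backs to $\Isom_S(\mathcal X,\mathcal Y)$ are identified, so the two markings become sections of one covering. These sections agree on an open and closed subspace, which represents the marked isomorphisms.

Hence, for any object $\mathcal X\to S$ of $\St$, the fibre product $P=S\times_\St U$ is a complex space. It parametrizes isomorphisms between the pull-backs of $\mathcal X$ and $\mathcal K$ to $S\times U$. The projection $P\to S$ is surjective by the choice of $U$. Formal versality of $\mathcal K$ is exactly the lifting criterion for $P\to S$. Markings play no role in this, since over an Artinian base a marking is just a marking of the closed fibre. So $P\to S$ is smooth.

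Taking $S=U$ shows that $R\rightrightarrows U$ is smooth. The functor from its stackification to $\St$ is fully faithful by the definition of $R$. Since $P\to S$ has local sections, every object of $\St$ is locally a pull-back of $\mathcal K$. The functor is therefore an equivalence.
\end{proof}

\section{Local actions on a smooth groupoid.}\label{seclocal}

Let $R\rightrightarrows U$ be any smooth groupoid, let $x\in U$, and put $G=s^{-1}(x)\cap t^{-1}(x)$.

\subsection{Minimal groupoids.}
We call the groupoid \emph{minimal at $x$} if $G$ is an open subspace of the manifold $s^{-1}(x)$.

\begin{lemma}\label{minimal}
\begin{enumerate}[\rm(i)]
\item $G$ is a complex Lie group. The groupoid is minimal at $x$ if the differential of $t|_{s^{-1}(x)}$ vanishes at $1_x$.
\item There is a locally closed subspace $U'\ni x$ such that the restriction of the groupoid to $U'$ is smooth, is minimal at $x$, and presents an open substack.
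\end{enumerate}
\end{lemma}

\begin{proof}
(i) Left multiplication by $g\in s^{-1}(x)$ identifies $G$, as a complex space, with the fibre of $t|_{s^{-1}(x)}$ through $g$. So the kernel of the differential of $t|_{s^{-1}(x)}$ has constant dimension, and the map has locally constant rank. Its fibre $G$ is thus a manifold. By right translation, the rank is the same at all points of $G$. If it is zero, $G$ is open in $s^{-1}(x)$.

(ii) Let $c$ be the rank at $1_x$. Choose $\varphi:(U,x)\to(\C^c,0)$ such that $\varphi\circ t|_{s^{-1}(x)}$ is a submersion at $1_x$. Then $(s,\varphi\circ t):R\to U\times\C^c$ is smooth at $1_x$. Let $U'$ be a small neighbourhood of $x$ in $\varphi^{-1}(0)$, and let $P=t^{-1}(U')$. Then $s:P\to U$ is smooth at $1_y$ for all $y\in U'$.

We check the lifting criterion at the other points of $P$. Take $\gamma:A\to P$ and an extension $v:A'\to U$ of $s\gamma$. Since $R$ is smooth, $\gamma$ extends to $\gamma':A'\to R$ with $s\gamma'=v$. The unit $1_{t\gamma}:A\to P$ extends to $\delta:A'\to P$ with $s\delta=t\gamma'$. The product $\delta\gamma'$ is the required lift.

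So $s:P\to U$ is smooth, and by base change the restricted groupoid is smooth. The image $s(P)$ is open and invariant, and $P\to s(P)$ has local sections. Hence the restrictions to $U'$ and to $s(P)$ present the same open substack. Finally, the differentials of $t$ and $\varphi\circ t$ on $s^{-1}(x)$ have the same kernel at $1_x$. So the restriction to $U'$ is minimal by (i).
\end{proof}

\subsection{Construction of the local action.}
Assume from now on that the groupoid is minimal at $x$. Let $H\subset G$ be the complexification of a compact group $L$, with Haar probability measure $dk$. Let $\g$ be the Lie algebra of $G$.

The submanifold $L$ is totally real, so it has a basis of Stein neighbourhoods in $H$ and in $G$ \cite[Chapter 3]{Fo}. A holomorphic function on an open set of $H^r$ that vanishes on $L^r$ vanishes near $L^r$.

\begin{lemma}\label{identity}
Let $\phi$ and $\psi$ be morphisms from a neighbourhood of $L^r\times\{x\}$ in $H^r\times U$ to a complex space. Suppose they agree on $\{l\}\times A$ for every $l\in L^r$ and every Artinian subspace $A\subset U$ centred at $x$. Then they agree near $L^r\times\{x\}$.
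\end{lemma}

\begin{proof}
The question is local at $(l,x)$, so we may assume that $\phi$ and $\psi$ are functions. On $H^r\times A$, their difference is a holomorphic function near $l$ with values in the finite-dimensional space $\mathcal O_A$. It vanishes on $L^r$, hence near $l$. As $A$ is arbitrary, the germ of $\phi-\psi$ lies in every power of the maximal ideal, and is zero.
\end{proof}

\begin{proposition}\label{action}
There is a morphism $a$ from a neighbourhood of $L\times\{x\}$ in $H\times U$ to $R$ such that
\begin{equation}\label{norm}
s(a(h,u))=u,\qquad a(h,x)=h,\qquad a(1,u)=1_u,
\end{equation}
and such that, with $h\cdot u:=t(a(h,u))$,
\begin{equation}\label{cocycle}
a(hh',u)=a(h,h'\cdot u)\,a(h',u)
\end{equation}
near $L\times L\times\{x\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates near $L$.}
Let $\Omega$ be a relatively compact Stein neighbourhood of $L$ in $G$. A Stein subvariety of a complex space has a Stein neighbourhood, by Siu's theorem \cite{Si}. So $\Omega$ is closed in some Stein open set $N\subset R$. Embed $\Omega$ as a closed submanifold of some $\C^M$, and extend the embedding to $N$ by Cartan's Theorem B. A closed submanifold of $\C^M$ is a holomorphic retract of a neighbourhood (Docquier--Grauert, see \cite[Chapter 3]{Fo}). After shrinking $N$, we obtain a morphism $\pi:N\to G$ which is the identity on $\Omega$. Replacing $\pi(g)$ by $\pi(g)\pi(1_{s(g)})^{-1}$, we may assume $\pi(1_u)=1$.

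The morphism $(\pi,s):N\to G\times U$ is a morphism of smooth spaces over $U$. By minimality, on the fibre over $x$ it is the identity near $L$. So it is a local isomorphism along $L$. It is injective on the compact set $L$, so it maps a neighbourhood of $L$ isomorphically onto a neighbourhood of $L\times\{x\}$. Denote the inverse by $(g,u)\mapsto[g,u]$. Then $[g,x]=g$ and $[1,u]=1_u$.

\emph{Step 2: the equation.}
Let $\log$ be the local inverse of $\exp:\g\to G$. The formula
\[
\Psi(l,k,\xi,\eta,u)=\log\Big(l^{-1}\,\pi\big([le^{\xi},u]\,[ke^{\eta},u]^{-1}\big)\,k\Big)
\]
defines a $\g$-valued holomorphic function near $L\times L\times\{(0,0,x)\}$ in $H\times H\times\g\times\g\times U$. We have
\begin{equation}\label{lin}
\Psi(l,k,\xi,\eta,x)=\log(e^\xi e^{-\eta})=\xi-\eta+\text{terms of order at least }2.
\end{equation}
Shrink $U$ and embed it as a closed subspace of a ball $B_0\subset\C^n$. By Theorem B, $\Psi$ extends to $W\times W\times D\times D\times B_0$, where $W$ is a small Stein neighbourhood of $L$ in $H$ and $D$ is a small ball about $0$ in $\g$. Shrinking these sets, we may assume that the extension is bounded.

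Let $E$ be the Banach space of bounded holomorphic maps $\xi:W\to\g$ with $\xi(1)=0$. For $\xi\in E$ small and $u\in B_0$, put
\[
F_{\xi,u}(l)=\int_L\Psi\big(l,k,\xi(l),\xi(k),u\big)\,dk,\qquad
\Phi(\xi,u)=F_{\xi,u}-F_{\xi,u}(1)\in E.
\]
The map $\Phi$ is bounded, and its value at each $l\in W$ is holomorphic in $(\xi,u)$. So $\Phi$ is holomorphic. By \eqref{lin}, $\Phi(0,x)=0$ and $\partial_\xi\Phi(0,x)$ is the identity of $E$. The implicit function theorem gives a holomorphic map $u\mapsto\xi_u\in E$, defined near $x$, with $\xi_x=0$ and $\Phi(\xi_u,u)=0$. Set
\[
a(l,u)=[\,le^{\xi_u(l)},u\,].
\]
Then \eqref{norm} holds.

\emph{Step 3: uniqueness over Artinian spaces.}
Let $A$ be Artinian, with maximal ideal $\m\subset\mathcal O_A$, and let $u:A\to U$ be centred at $x$. Every morphism $A\to R$ centred at $l\in L$ and with source $u$ can be written uniquely as $[le^\xi,u]$ with $\xi\in\g\otimes\m$. By a \emph{lift over $u$} we mean a collection
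\[
\gamma(l)=[le^{\xi(l)},u]\qquad(l\in L)
\]
where $\xi:L\to\g\otimes\m$ is continuous and $\xi(1)=0$. Call it \emph{balanced} if
\[
F_\gamma(l)=\int_L\log\Big(l^{-1}\pi\big(\gamma(l)\gamma(k)^{-1}\big)k\Big)\,dk\ \in\ \g\otimes\m
\]
does not depend on $l\in L$. By Step 2, the lift $l\mapsto a(l,u)$ is balanced.

It is the only balanced lift over $u$. Indeed, let $\gamma$ and $\gamma'$ be balanced, given by $\xi$ and $\xi'$. Suppose that $\delta=\xi-\xi'$ takes values in $\g\otimes\m^j$, which is true for $j=1$. Taylor's formula and \eqref{lin} give
\[
F_\gamma(l)-F_{\gamma'}(l)\equiv\delta(l)-\int_L\delta(k)\,dk\pmod{\m^{j+1}}.
\]
So $\delta$ is constant modulo $\m^{j+1}$. Since $\delta(1)=0$, it takes values in $\g\otimes\m^{j+1}$. By induction, $\delta=0$.

\emph{Step 4: the group law.}
Let $\gamma(l)=a(l,u)$ and fix $m\in L$. Then
\[
\gamma'(l):=\gamma(lm)\gamma(m)^{-1}
\]
is a lift over $m\cdot u$, which is again centred at $x$. We have $\gamma'(l)\gamma'(k)^{-1}=\gamma(lm)\gamma(km)^{-1}$, and therefore
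\[
l^{-1}\pi\big(\gamma'(l)\gamma'(k)^{-1}\big)k
=m\Big((lm)^{-1}\pi\big(\gamma(lm)\gamma(km)^{-1}\big)(km)\Big)m^{-1}.
\]
Take logarithms and integrate over $k$. Invariance of the Haar measure gives
\[
F_{\gamma'}(l)=\Ad_m F_\gamma(lm).
\]
So $\gamma'$ is balanced, and $\gamma'(l)=a(l,m\cdot u)$ by Step 3. This is \eqref{cocycle} for $h,h'\in L$ and for Artinian $u$ centred at $x$. Lemma \ref{identity} completes the proof.
\end{proof}

\section{The slice theorem.}\label{secslice}

We now prove Theorem \ref{slice}. By Lemma \ref{minimal}, we may replace $\St$ by an open substack presented by a groupoid $R\rightrightarrows U$ that is minimal at $x$. Let $a$ be given by Proposition \ref{action}. We shrink $U$ around $x$ when needed, and restrict $R$ accordingly.

\subsection{Linearization.}
Let $T$ be the Zariski tangent space of $U$ at $x$. For $h$ near $L$, let $\rho(h)$ be the differential of $u\mapsto h\cdot u$ at its fixed point $x$. By \eqref{cocycle}, $\rho|_L$ is a representation. It extends to a holomorphic representation of $H$, which agrees with $\rho$ near $L$.

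Choose $j:(U,x)\to(T,0)$ whose differential is the identity. Following H.~Cartan, put
\[
\iota(u)=\int_L\rho(k)^{-1}j(k\cdot u)\,dk.
\]
The integral is computed by extending the integrand to an ambient manifold, as in Step 2 above. The differential of $\iota$ at $x$ is the identity, so $\iota$ is an embedding near $x$. On Artinian points centred at $x$ we have $\iota(m\cdot u)=\rho(m)\iota(u)$ for $m\in L$. By Lemma \ref{identity}, this holds near $L\times\{x\}$ in $H\times U$.

We identify $U$ with its image and write $hv$ for $\rho(h)v$. Fix an $L$-invariant Hermitian norm on $T$. After shrinking, $U$ is a closed subspace of a ball $B=\{|v|<r\}$, with $x=0$. Consider the open subspace
\[
\Gamma=\{(h,u)\in H\times U\mid hu\in B\}.
\]
If $r$ is small, there is a neighbourhood $W=W^{-1}$ of $L$ in $H$ with the following properties.
\begin{enumerate}[(a)]
\item The morphism $a$ is defined on $\Gamma\cap(W\times U)$, and $t(a(h,u))=hu$ there. In particular, for such $(h,u)$, the map $h$ sends the germ $(U,u)$ isomorphically onto $(U,hu)$, with inverse $h^{-1}$.
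\item The identity \eqref{cocycle} holds whenever $h,h',hh'\in W$ and $u,h'u,hh'u\in B$.
\end{enumerate}

\subsection{The space $Z$.}
The polar decomposition $h=k\exp(i\eta)$ is a diffeomorphism $L\times\operatorname{Lie}(L)\to H$. The element $i\eta$ acts on $T$ by a Hermitian operator, so $\tau\mapsto|\exp(i\tau\eta)v|^2$ is a convex function. Hence
\begin{equation}\label{convex}
v\in B,\ \ k\exp(i\eta)v\in B\quad\Longrightarrow\quad k\exp(i\tau\eta)v\in B\ \text{ for }0\le\tau\le1.
\end{equation}

Let $(h,u)\in\Gamma$. Write $h=kw^n$ with $w=\exp(i\eta/n)\in W$. By \eqref{convex}, all the points $w^ju$ with $0\le j\le n$ lie in $B$. Applying (a) repeatedly, we see that $h$ maps $(U,u)$ isomorphically onto $(U,hu)$.

It follows that $hU\cap B=U\cap hB$ as complex spaces, for every $h\in H$. So the closed subspaces $hU\subset hB$ glue to a closed subspace $Z'$ of the open set $HB\subset T$, with $Z'\cap B=U$. It is invariant under each element of $H$. Since $H$ is a manifold, the action restricts to a morphism $H\times Z'\to Z'$. The open subset $U$ meets every orbit, so $[Z'/H]$ is presented by the groupoid $\Gamma\rightrightarrows U$.

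To obtain a Stein space, let $p_1,\dots,p_N$ be homogeneous generators of $\C[T]^H$, of degrees $d_i>0$. Their common zeros are the vectors whose orbit closure contains $0$. So the compact set
\[
Q=\{v\mid |v|=1\text{ and }|hv|\ge1\text{ for all }h\in H\}
\]
contains no common zero, and $\max_i|p_i|\ge c>0$ on $Q$. Let $v\notin HB$, and let $v_0$ be a point of least norm in $\overline{Hv}$. Then $|v_0|\ge r$ and $v_0/|v_0|\in Q$. Hence
\[
\max_i|p_i(v)|=\max_i|p_i(v_0)|\ge\varepsilon:=c\min_i r^{d_i}.
\]
Thus the invariant Stein open set $T_\varepsilon=\{v\mid |p_i(v)|<\varepsilon\text{ for all }i\}$ is contained in $HB$. (If there are no non-constant invariants, then $HB=T$ and we put $T_\varepsilon=T$.) Define $Z=Z'\cap T_\varepsilon$ and $z=0$.

\subsection{The morphism $f$.}

\begin{lemma}\label{extend}
The germ of $a$ along $L\times U$ extends to a morphism of groupoids $\hat a:\Gamma\to R$ over the identity of $U$.
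\end{lemma}

\begin{proof}
For $u_*\in U$, put $\Omega(u_*)=\{h\in H\mid hu_*\in B\}$. By \eqref{convex}, this open set deformation retracts onto $L$.

Fix $(h_*,u_*)\in\Gamma$, and choose a path in $\Omega(u_*)$ from a point of $L$ to $h_*$. Subdivide it by points $h_0\in L$, $h_1,\dots,h_n=h_*$, so finely that the quotient of any two points of one piece lies in a fixed small neighbourhood of $1$. Consider the germ at $(h_*,u_*)$ of
\begin{equation}\label{chain}
(h,u)\longmapsto a(hh_n^{-1},h_nu)\,a(h_nh_{n-1}^{-1},h_{n-1}u)\cdots a(h_1h_0^{-1},h_0u)\,a(h_0,u).
\end{equation}
By (b), this germ does not change if the subdivision is refined. Nor does it change if one of the $h_j$ is moved slightly in $\Omega(u_*)$, with $h_0$ kept in $L$. So it depends only on the homotopy class of the path, the initial point being free to move in $L$. There is exactly one such class, because $\Omega(u_*)$ deformation retracts onto $L$.

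For a point $(h',u')$ close to $(h_*,u_*)$, we may use the same path followed by a short path from $h_*$ to $h'$. By (b), formula \eqref{chain} then also represents the germ attached to $(h',u')$. The germs therefore define a morphism $\hat a:\Gamma\to R$. It has source $u$ and target $hu$, and it agrees with $a$ near $L\times U$.

It remains to prove that
\[
\hat a(h_2h_1^{-1},h_1u)\,\hat a(h_1,u)=\hat a(h_2,u)
\]
for $(h_1,u),(h_2,u)\in\Gamma$. It suffices to take for $u$ an Artinian point $A\to U$, centred at some $u_*$. Both sides are then morphisms $\Omega(u_*)^2\times A\to R$, and they agree near $L^2\times A$ by (b). Every component of the manifold $\Omega(u_*)^2$ meets $L^2$, and $R$ is Hausdorff. So they agree everywhere, by the identity theorem.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{slice}]
The morphism $\hat a$ induces $[Z'/H]\to\St$. Let $f$ be its restriction to $[Z/H]$. On stabilizers, $f$ gives a homomorphism $H\to G$ which is the inclusion near $L$, hence everywhere. The morphism $Z'\to\St$ is $H$-invariant, and on $U$ it is the given atlas. The translates of $U$ cover $Z'$, so $f$ is smooth.

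Suppose that $H$ is open in $G$. By \eqref{norm} and minimality, the map
\[
\partial_ha(1,u):\operatorname{Lie}(H)\longrightarrow T_{1_u}s^{-1}(u)
\]
is an isomorphism for $u=x$. If $r$ was chosen small enough, it is an isomorphism for all $u\in U$.

For $y\in U$, every $H$-orbit in $Z'\times_\St y$ meets the open subset $U\times_\St y=s^{-1}(y)$. There, an element $h$ close to $1$ acts by $g\mapsto a(h,t(g))\,g$. The differential of this orbit map at $h=1$ is $\partial_ha(1,t(g))$ followed by right translation by $g$, so it is an isomorphism. The orbits are therefore open and the stabilizers discrete. Thus $f$ is \'etale.
\end{proof}

\section{The structure of the Teichm\"uller and Riemann moduli stacks.}\label{secstructure}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Proposition \ref{atlas}. For (ii), restrict the groupoid of that proposition to the Kuranishi space $K_0$ of $X_0$. Let $w$ be a tangent vector to $s^{-1}(0)$ at $1_0$. It consists of a vector $dt(w)\in T_0K_0$ and a trivialization of the corresponding first-order deformation of $X_0$. The Kodaira--Spencer map is injective, so $dt(w)=0$. By Lemma \ref{minimal}, the groupoid is minimal at $0$.

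We can therefore apply Section \ref{secslice} with $U=K_0$. We obtain a Stein $H$-space $Z$ with $(Z,z)=(K_0,0)$, and a morphism $[Z/H]\to\St$ which is given near $z$ by the Kuranishi family. Such a morphism is the same thing as an $H$-equivariant object $\mathcal Z\to Z$ of $\St$. The remaining assertions are those of Theorem \ref{slice}.
\end{proof}

\begin{remark}
The relative dimension of an atlas at a point is at least the dimension of the stabilizer. So a bound on $h^0$ is necessary for an atlas of constant relative dimension, which is what the construction of \cite{M1} aims at. The atlas of Proposition \ref{atlas} has the least possible relative dimension at the centre of each chart.
\end{remark}

\begin{remark}\label{reductive}
Theorem \ref{main}(ii) fails for non-reductive $H$. Let $X_0$ be an elliptic curve and let $H=\Aut^1(X_0)$ be its group of translations. A compact connected complex group acts trivially near a fixed point. An equivariant Kuranishi family would thus give a non-trivial action of $H$ on every nearby elliptic curve. All these curves would be isogenous to $X_0$, which is false. Doan \cite{D1} gives a projective counterexample in which the group is linear.
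\end{remark}

\begin{remark}
In Theorem \ref{slice}, $f$ cannot always be chosen representable. Take the classifying stack of the Tate family of groups over the disc, with fibre $\C^*/q^{\Z}$ over $q\ne0$ and $\C^*$ over $0$. An \'etale chart $[Z/\C^*]$ through the central point induces surjections $\C^*\to\C^*/q^\Z$ on some stabilizers, and these are not injective.
\end{remark}

\section{Examples.}\label{secex}

Both examples are blow-ups. Let $Y$ be a simply connected compact complex manifold of dimension at least $2$. Let $P\subset Y^m$ be the space of $m$-tuples of distinct points. Blowing up the $m$ tautological sections of $Y\times P$ gives a smooth family $\mathcal B\to P$. We write $\mathcal B_p$ for its fibres and $X$ for their underlying oriented manifold.

\begin{lemma}\label{blowup}
\begin{enumerate}[\rm(i)]
\item The family $\mathcal B$ has a marking. If a connected complex Lie group acts holomorphically on $Y$, then each of its elements $g$ induces isomorphisms $\mathcal B_p\to\mathcal B_{gp}$ in $\T(X)$.
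\item If $v=(v_i)\in T_pP$ has zero Kodaira--Spencer class, there is a holomorphic vector field $w$ on $Y$ with $w(p_i)=v_i$ for all $i$. Every holomorphic vector field on $\mathcal B_p$ comes from one on $Y$ that vanishes at all the $p_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The diagonals of $Y^m$ have real codimension at least $4$, so $P$ is simply connected. The covering that defines markings therefore has a section. A connected group acting on this covering preserves each sheet.

(ii) If the class vanishes, $v$ lifts to a holomorphic section of $T\mathcal B|_{\mathcal B_p}$. Its image in $T(Y\times P)$ is $(w,v)$, where $w$ is a vector field on $Y$ by Hartogs' theorem. Consider the point of the exceptional divisor given by a line $d\subset T_{p_i}Y$. The differential of the blow-down at this point shows that $w(p_i)-v_i\in d$. Since $d$ is arbitrary, $w(p_i)=v_i$. The same argument with $v=0$ gives the last assertion.
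\end{proof}

We also use the following consequence of Proposition \ref{atlas}. A marked family over a disc is induced near $0$, with its marking, by a map $\kappa$ to the Kuranishi space of the central fibre. If the Kodaira--Spencer class of the family is non-zero, then $\kappa$ is an embedding near $0$.

\begin{example}{\bf A rational surface.}
We prove Theorem \ref{sharp}(i). The mechanism is that of the non-proper free actions on binary forms in \cite[Example 0.4]{MFK}.

View $\PP^2$ as the projective space of polynomials of degree at most $2$ in $z$, that is, as the space of unordered pairs of points of $\PP^1$. The pairs $\{c,c\}$ form a conic $C$, whose group of projective transformations is $\mathrm{PGL}_2(\C)$. The pairs $\{c,\infty\}$ form the tangent line $\ell$ to $C$ at $o=\{\infty,\infty\}$.

Let $Y$ be obtained by blowing up $o$, and then four more times the point over $o$ of the strict transform of $C$. The final strict transform of $C$ has self-intersection $-1$. The connected group $\mathrm{Aff}$ of maps $z\mapsto\alpha z+\beta$ preserves $C$ and $o$, so it acts on $Y$.

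Consider an automorphism of $Y$, or of a blow-up of $Y$ at points of $\PP^2\setminus C$, that acts trivially on $H^2$. It preserves the class of a line and every irreducible curve of negative self-intersection. So it comes from a projective transformation preserving $C$, $o$ and each additional blown-up point. In particular it belongs to $\mathrm{Aff}$. It follows that the holomorphic vector fields on $Y$ are those of $\mathrm{Aff}$.

Take $m=2$, and for small $\epsilon\in\C$ put
\[
p(\epsilon)=\big(\{0,1/\epsilon\},\{1,1+1/\epsilon\}\big),\qquad
p'(\epsilon)=\big(\{0,1/\epsilon\},\{1,-1+1/\epsilon\}\big).
\]
These are holomorphic discs in $P$ through $p(0)=p'(0)=(\{0,\infty\},\{1,\infty\})$. Let $X_0=\mathcal B_{p(0)}$. An affine map fixing $0$ and $1$ is the identity, so $\Aut^1(X_0)=\{1\}$.

The first component of $p(\epsilon)$ is the class of the polynomial $z-\epsilon z^2$, which moves transversally to $\ell$ at $\epsilon=0$. The vector fields of $\mathrm{Aff}$ are tangent to $\ell$. By Lemma \ref{blowup}(ii), the family $\mathcal B_{p(\epsilon)}$ has non-zero Kodaira--Spencer class. So its classifying map $\kappa$ to $K_0$ is an embedding near $0$.

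For $\epsilon\ne0$, the translation $z\mapsto z-1/\epsilon$ sends $p(\epsilon)$ to $p(-\epsilon)$. By Lemma \ref{blowup}(i), the distinct points $\kappa(\epsilon)$ and $\kappa(-\epsilon)$ are isomorphic in $\T(X)$. Likewise, the involution $z\mapsto1/\epsilon-z$ fixes $p'(\epsilon)$, and so defines a non-trivial element of $\Aut^1(\mathcal B_{p'(\epsilon)})$. Letting $\epsilon$ tend to $0$ proves Theorem \ref{sharp}(i). In particular, no neighbourhood of $X_0$ in $\T(X)$ is a complex space.
\end{example}

\begin{example}{\bf A blown-up Calabi--Eckmann threefold.}
We prove Theorem \ref{sharp}(ii). Choose $\lambda_1,\lambda_2$ close to $1$ and $\lambda_3,\lambda_4$ close to $i$, and put $\omega_j=2\pi i/\lambda_j$. For a generic choice, the $\lambda_j$ are linearly independent over $\mathbb Q$, and $\Lambda=\sum_j\Z\omega_j$ is dense in $\C$. Let $\C^4$ act on $(\C^2\setminus0)\times(\C^2\setminus0)$ by
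\[
c\cdot(z_1,z_2,z_3,z_4)=(e^{\lambda_1c_1}z_1,\dots,e^{\lambda_4c_4}z_4).
\]

We take the quotient by the diagonal subgroup $\C\subset\C^4$, as in \cite{LN}. Along one of its orbits, the logarithms of the norms of the two factors define a map $\C\to\mathbb R^2$. Its differential is uniformly close to a fixed isomorphism, so it is a diffeomorphism. Each orbit thus meets $\mathbb S^3\times\mathbb S^3$ once and transversally. The quotient is a compact complex threefold $Y$, diffeomorphic to $\mathbb S^3\times\mathbb S^3$, on which $\C^4/\C$ acts.

The vector fields of this action trivialize the tangent bundle of the open set $(\C^*)^4/\C$. A holomorphic function on this open set is a Laurent series involving only monomials $z^n$ with $\sum_jn_j\lambda_j=0$, so it is constant. Hence the space of holomorphic vector fields on $Y$ is $\C^4/\C$.

For $j\in\{1,2\}$ and $k\in\{3,4\}$, let $E_{jk}\subset Y$ be the curve on which only $z_j$ and $z_k$ are non-zero. The parametrization $(z_j,z_k)=(e^{\lambda_j\theta},1)$ identifies it with $\C/(\Z\omega_j+\Z\omega_k)$, and $c$ acts on it by
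\[
\theta\longmapsto\theta+c_j-c_k.
\]
Let $X_\theta$ be the blow-up of $Y$ at the origins of $E_{13}$, $E_{14}$, $E_{23}$ and at the point $\theta$ of $E_{24}$. A vector field that vanishes at the first three points has $c_1=c_3=c_4=c_2$, so it is zero. By Lemma \ref{blowup}(ii), $X_0$ has no non-zero vector field, and the family $X_\theta$ has non-zero Kodaira--Spencer class. Its classifying map $\kappa$ therefore embeds a disc in $K_0$.

Let $\omega=\sum_jn_j\omega_j\in\Lambda$. The element $c=(0,\,n_3\omega_3,\,0,\,-n_1\omega_1)$ fixes the first three points. It translates $E_{24}$ by $n_1\omega_1+n_3\omega_3$, which equals $\omega$ modulo the periods of $E_{24}$. By Lemma \ref{blowup}(i), $X_\omega$ is isomorphic to $X_0$ in $\T(X)$. Since $\Lambda$ is dense, this proves Theorem \ref{sharp}(ii).
\end{example}

\begin{remark}
These examples are local. They do not solve the problem, posed in \cite{M1}, of finding an entire component of $\mathcal I$ with trivial groups $\Aut^1$ and non-trivial holonomy. Nor do they settle the other half of the conjecture of \cite{M3}, that exceptional points can be dense in a non-K\"ahler component.
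\end{remark}

\end{document}
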